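\documentclass[11pt,a4paper,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbf H}
\newcommand{\g}{\mathfrak g}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Isom}{Isom}

\title[Incoherence of Kleinian groups and lattices]{On incoherence of large Kleinian groups and higher rank lattices}
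\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there is an absolute constant $\varepsilon_0>0$ such that a coherent Kleinian group in dimension $n\geq4$, for instance a free-by-cyclic one, has critical exponent at most $n-1-\varepsilon_0$. We also prove that a lattice in a semisimple Lie group is incoherent as soon as one simple factor lies outside an explicit finite list. In both cases the poison subgroup comes from a single right-angled reflection group of hyperbolic $4$-space.
\end{abstract}

\maketitle

\section{Introduction}

A group is \emph{coherent} if all of its finitely generated subgroups are finitely presented. Like subgroup separability, coherence says that finitely generated subgroups are tame, and hyperbolic 3-manifold groups have both properties. Coherence holds for all 3-manifold groups \cite{Scott}, free-by-cyclic groups \cite{FH} and one-relator groups \cite{JL}.

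The failure of either property is usually certified by a ``poison'' subgroup. Kudlinska \cite{Kud} found the link group of Niblo--Wise \cite{NW} in every free-by-cyclic group whose monodromy is polynomially growing and of infinite order, and deduced that these groups are not subgroup separable. She asked whether, for monodromies of mixed growth, separability singles out the groups which come from 3-manifolds. For groups acting on hyperbolic space $\Hy^n$ with $n\geq4$, the standard poison subgroups are assembled from fibred 3-manifolds in totally geodesic subspaces \cite{KP,BM,KPV,Kap,Sun}. To find these one needs the group to contain arithmetic or reflection pieces. The aim of this paper is to produce poison subgroups for coherence with no such hypothesis, and without assuming finite covolume. We write $\delta(\Gamma)$ for the critical exponent of a discrete group $\Gamma$.

\begin{thmx}\label{main}
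There is an absolute constant $\varepsilon_0>0$ with the following property. Let $n\geq4$ and let $\Gamma\leq\Isom(\Hy^n)$ be a virtually torsion-free discrete group with $\delta(\Gamma)>n-1-\varepsilon_0$. Then $\Gamma$ has a convex cocompact subgroup $H$ which is the fundamental group of a compact non-positively curved square complex of positive Euler characteristic. The group $H$, and hence $\Gamma$, is incoherent.
\end{thmx}

Lattices have critical exponent $n-1$, and so do their normal subgroups with amenable quotient \cite{Roblin}. Theorem~\ref{main} therefore has the following consequence.

\begin{corx}\label{cor}
Let $n\geq4$ and let $\Gamma\leq\Isom(\Hy^n)$ be discrete and virtually torsion-free.
\begin{enumerate}
\item If $\Gamma$ is a free-by-cyclic group, a one-relator group or a 3-manifold group, then $\delta(\Gamma)\leq n-1-\varepsilon_0$.
\item If $\Gamma$ is a lattice, or a normal subgroup of a lattice with amenable quotient, then $\Gamma$ is incoherent.
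\end{enumerate}
\end{corx}

The bound on $n$ is sharp, since a fibred cusped hyperbolic 3-manifold gives a free-by-cyclic lattice in $\Isom(\Hy^3)$. The closest precedent for (1) is the work of Bowen \cite{Bowen15}, extending that of Doyle \cite{Doyle} on Schottky groups. Bowen obtains a gap for free groups when $n\geq4$ is even, and for geometrically finite groups isomorphic to subgroups of hyperbolic 3-manifold groups when $n=4$. His argument uses the middle $L^2$-Betti number of $\Hy^n$, which is not available in odd dimensions.

The incoherence of lattices in (2) was conjectured by Wise. Kapovich \cite[Conjecture~1.1]{Kap} extended the conjecture to lattices in all semisimple Lie groups not locally isomorphic to $\mathrm{SL}_2(\R)$ or $\mathrm{SL}_2(\C)$. Our construction is insensitive to the rank.

\begin{thmx}\label{lattices}
Let $G_0$ be a connected semisimple Lie group with finite centre. Suppose that some simple factor of $G_0$ is locally isomorphic to one of
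\begin{gather*}
\mathrm{SO}(p,q),\ \mathrm{SU}(p,q),\ \mathrm{Sp}(p,q)\qquad(p\geq4,\ q\geq1),\\
\mathrm{SL}_n(\R),\ \mathrm{SL}_n(\C),\ \mathrm{SL}_n(\mathbb H),\ \mathrm{SO}_n(\C),\ \mathrm{Sp}_{2n}(\R),\ \mathrm{Sp}_{2n}(\C),\ \mathrm{SO}^*(2n)\qquad(n\geq5).
\end{gather*}
Then every lattice in $G_0$ is incoherent.
\end{thmx}

Only finitely many non-compact simple Lie algebras are missing from this list. Theorem~\ref{lattices} applies to the cocompact lattices in $\mathrm{SL}_n(\R)$ defined by division algebras of prime degree $n\geq5$, which have no smaller semisimple arithmetic subgroups in which to look for a poison subgroup. It says nothing about Serre's question on the coherence of $\mathrm{SL}_3(\Z)$. We also do not decide whether our subgroups $H$ are subgroup separable, so we ask:

\begin{question}
Does a subgroup separable discrete subgroup of $\Isom(\Hy^n)$, where $n\geq4$, have critical exponent bounded away from $n-1$?
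\end{question}

Both theorems are special cases of one statement. In Section~\ref{sec:poison} we construct a right-angled Coxeter group $W\leq\mathrm O^+(4,1)=\Isom(\Hy^4)$, generated by $240$ reflections $\sigma_p$. Call a closed subgroup $G\leq\mathrm{GL}_N(\R)$ \emph{admissible} if it contains a copy of $\mathrm O^+(4,1)$ acting on $\R^N$ as a direct sum of $j\geq1$ standard representations and a trivial representation.

\begin{thmx}\label{general}
There is an absolute constant $\kappa>0$ with the following property. Let $G$ be admissible and let $\Gamma\leq G$ be discrete. Suppose that $\Gamma\backslash G$ carries an absolutely continuous probability measure which each $\sigma_p$ moves by at most $\kappa$ in total variation. Then there are a compact connected non-positively curved square complex $Z$ with $\chi(Z)>0$ and $\pi_1Z\leq W$, and an embedding $\rho\colon\pi_1Z\to\Gamma$ such that $\log\|\rho(h)\|$ grows linearly with the word length of $h$. In particular, $\Gamma$ is incoherent.
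\end{thmx}

Bowen \cite{Bowen09} showed that a free subgroup of a Lie group can be virtually perturbed into a lattice, by closing up pseudo-orbits indexed by a tree. We follow his strategy for $W$, which is not virtually free. The difficulty, as in the work of Kahn--Markovic \cite{KM}, is that the pieces on the two sides of a wall must match exactly, and here the walls have non-abelian fundamental groups. We first build a random perturbation of the fundamental chamber whose law is almost symmetric in every mirror. We then choose the walls in advance and assemble chambers along them. The weights which solve the resulting gluing equations are modelled on Woodhouse's proof of Leighton's theorem for graphs with fins \cite{Woodhouse}. The use of gluing equations followed by finite covers is familiar from Agol's work \cite{Agol13}. Finally, incoherence follows from positive Euler characteristic by a theorem of Fisher--S\'anchez-Peralta \cite{FSP}.

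\section{Background}

\subsection{Right-angled Coxeter groups}

Let $L$ be a finite triangle-free graph with vertex set $S$. We write $p\sim q$ for adjacency and $\lk(p)$ for the set of neighbours of $p$. Let
\[W=\langle\, S\mid p^2\ (p\in S),\ (pq)^2\ (p\sim q)\,\rangle\]
and let $\Sigma$ be its Davis complex \cite{Davis}, a CAT(0) square complex whose vertex links are copies of $L$.

\begin{defn}
Let $T\subseteq S$. A \emph{partial $T$-set} is a finite set $\Omega$ together with, for each $p\in T$, an involution $\omega\mapsto\omega p$ of a subset of $\Omega$. Fixed points are allowed. We require that if $p\sim q$ and both $\omega p$ and $\omega q$ are defined, then $(\omega p)q$ and $(\omega q)p$ are defined and equal. A point $\omega$ is \emph{complete} if $\omega p$ is defined for all $p\in T$.
\end{defn}

A partial $S$-set $\Omega$ determines a square complex $Z(\Omega)$. Its vertex set is $\Omega\times(\Z/2)^S$. An edge of colour $p$ joins $(\omega,e)$ to $(\omega p,e+1_p)$, and every 4-cycle coloured $pqpq$ with $p\sim q$ bounds a square. The link of $(\omega,e)$ is the full subgraph $L_\omega\subseteq L$ spanned by those $p$ for which $\omega p$ is defined. Hence
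\begin{equation}\label{euler}
\chi(Z(\Omega))=2^{|S|}\sum_{\omega\in\Omega}\Big(1-\tfrac12|V(L_\omega)|+\tfrac14|E(L_\omega)|\Big).
\end{equation}
The natural map $Z(\Omega)\to\Sigma/[W,W]$ is a local isometry, so the universal cover of each component $Z$ is a convex subcomplex of $\Sigma$ (see \cite{HW}). Thus $\pi_1Z$ is a torsion-free subgroup of $W$, and each of its elements is represented by a based edge loop whose colours spell a reduced word in $W$.

\subsection{Coherence and finite covers}

We use two deep results. The first is \cite[Theorem~1.2]{FSP}.

\begin{thm}\label{FSP}
Let $H$ be a virtually RFRS group of rational cohomological dimension at most $2$. Then all finitely generated subgroups of $H$ are of type $\mathrm{FP}_2(\mathbb Q)$ if and only if $b_2^{(2)}(H)=0$.
\end{thm}

Subgroups of right-angled Coxeter groups are virtually RFRS \cite{Agol08}. A compact aspherical 2-complex $Z$ satisfies $b^{(2)}_2(\pi_1Z)\geq\chi(Z)$ when $\pi_1Z$ is infinite. So if a component $Z$ of $Z(\Omega)$ has $\chi(Z)>0$ and is not simply connected, then $\pi_1Z$ is incoherent.

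The second is a consequence of Wise's Malnormal Special Quotient Theorem \cite{Wise,AGM} and of group-theoretic Dehn filling \cite{Osin}. These show that, for suitable $\dot H_i$ below, the quotient $F/\langle\!\langle N_1,\dots,N_r\rangle\!\rangle$ is residually finite and contains each $H_i/N_i$.

\begin{thm}\label{MSQT}
Let $H_1,\dots,H_r$ be a malnormal family of finitely generated subgroups of a finitely generated free group $F$. There are finite index subgroups $\dot H_i\leq H_i$ such that, for all finite index normal subgroups $N_i\lhd H_i$ with $N_i\leq\dot H_i$, some finite index normal subgroup $F'\lhd F$ satisfies $F'\cap H_i=N_i$ for every $i$.
\end{thm}

\subsection{Total variation}

For probability measures we write $\|\mu-\mu'\|=\sup_A|\mu(A)-\mu'(A)|$, and we say that they are \emph{within $\theta$} of each other if this is at most $\theta$.

\begin{lemma}\label{kernels}
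Suppose that the laws of two random pairs $(A,B)$ and $(A',B')$ are within $\theta$. Let $k(a)$ and $k'(a)$ be the conditional laws of $B$ given $A=a$ and of $B'$ given $A'=a$. Then $\mathbb E\|k(A)-k'(A)\|\leq2\theta$.
\end{lemma}

\begin{proof}
Let $B''$ have law $k'(A)$ given $A$. The law of $(A,B'')$ is within $\theta$ of that of $(A',B')$, hence within $2\theta$ of that of $(A,B)$. The latter distance equals $\mathbb E\|k(A)-k'(A)\|$.
\end{proof}

\section{The poison group}\label{sec:poison}

The graph $L$ will be the diamond-like configuration in $S^3$ known in solid state physics as the polytope $\{240\}$ \cite{MDSB}. We verify the properties that we need.

\begin{prop}\label{graph}
There are a $4$-regular bipartite graph $L$, with parts $X$ and $Y$ of size $120$, and vectors $v_p\in\R^{4,1}$ for $p\in S=X\sqcup Y$, such that:
\begin{enumerate}
\item $\langle v_p,v_p\rangle=1$, and for $p\neq q$ we have $\langle v_p,v_q\rangle=0$ if $p\sim q$ and $\langle v_p,v_q\rangle<-1$ otherwise;
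\item for every $q$, the four vectors $v_p$ with $p\sim q$ form a basis of $v_q^\perp$;
\item $L$ has no $4$-cycles.
\end{enumerate}
\end{prop}

\begin{proof}
Let $I$ be the binary icosahedral group of unit quaternions, which is the vertex set of the 600-cell, and let $\tau$ be the golden ratio. Two distinct elements of $I$ have inner product $\tau/2$ or at most $1/2$. Let $T\subset I$ be the vertex set of a tetrahedral cell, so that distinct elements of $T$ have inner product $\tau/2$. Let $s$ be the unit vector in the direction of $\sum_{t\in T}t$. For $t\in T$ we have
\[s\cdot t=\theta:=\tfrac14\sqrt{4+6\tau}=0.925\ldots\]
Five unit vectors with pairwise inner products $\tau/2$ would be linearly independent. Hence every $h\in I\smallsetminus T$ satisfies
\[s\cdot h\leq\frac{3\tau/2+1/2}{\sqrt{4+6\tau}}=0.790\ldots<\frac\tau2=0.809\ldots\]
Put $X=Is$ and $Y=I$, and join $hs$ to $ht$ for $h\in I$ and $t\in T$. Multiplication by a unit quaternion is an isometry. So adjacent vertices have inner product $\theta$, and all other pairs of distinct vertices have inner product at most $\tau/2$.

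Set $v_p=(p,\sqrt\theta)/\sqrt{1-\theta}$. Then $\langle v_p,v_q\rangle=(p\cdot q-\theta)/(1-\theta)$, and (1) follows from $2\theta>1+\tau/2$. The neighbours of $hs$ and of $h$ are $hT$ and $hT^{-1}s$ respectively. Both sets are linearly independent in $\R^4$, which gives (2). A 4-cycle would give two orthogonal planes of signature $(1,1)$ in $\R^{4,1}$, which is impossible.
\end{proof}

From now on $L$ is this graph, and the letters $x$ and $y$ denote elements of $X$ and $Y$. A complete point contributes $1-120+120=1$ to the sum in \eqref{euler}, and any other point contributes at least $-119$. We will use this in the following form.

\begin{lemma}\label{positive}
If a proportion greater than $239/240$ of the points of a partial $S$-set $\Omega$ are complete, then some component $Z$ of $Z(\Omega)$ has $\chi(Z)>1$. In particular $\pi_1Z$ is incoherent.
\end{lemma}

\begin{proof}
The average contribution of a vertex to $\chi(Z(\Omega))$ exceeds $1/2$. So some component $Z$ has $\chi(Z)$ greater than half its number of vertices. An isolated vertex has $\chi=1$, so we discard the isolated vertices first; this does not decrease the proportion of complete points. Every remaining component has at least two vertices, so $\chi(Z)>1$. As $Z$ is aspherical it is not simply connected, and Theorem~\ref{FSP} applies.
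\end{proof}

Let $\sigma_p$ be the reflection in $v_p^\perp$ and let $o=(0,0,0,0,1)\in\Hy^4$. The half-spaces $\langle\,\cdot\,,v_p\rangle\leq0$ intersect in a right-angled polyhedron $P$ containing $o$. Hence $p\mapsto\sigma_p$ identifies $W$ with a discrete group with fundamental domain $P$ \cite{Vinberg}. Non-adjacent mirrors of $P$ are a positive distance apart and $L$ has no triangles. So for some $r>0$, every ball of radius $r$ centred in $P$ is covered by the translates of $P$ under one or two commuting generators. It follows that $w\mapsto wo$ is a quasi-isometric embedding of $W$.

The next lemma is a form of the avalanche principle \cite{GS}.

\begin{lemma}\label{stable}
Let $G$ be admissible. There are a neighbourhood $\mathcal U$ of $1$ in $G$ and constants $c_1,c_2>0$ such that $\|g_1\cdots g_k\|\geq c_1e^{c_2k}$ whenever $p_1\cdots p_k$ is a reduced word in $W$ and $g_i\in\sigma_{p_i}\mathcal U$.
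\end{lemma}

\begin{proof}
Use a Euclidean norm on $\R^N$ adapted to the given decomposition and invariant under the stabiliser of $o$. Write $d(w)=d(o,wo)$. The singular values of $w\in W$ are $e^{d(w)}$ and $e^{-d(w)}$, each with multiplicity $j$, and $1$. Hence
\[\Lambda^jw=e^{jd(w)}\big(u_w\ell_w^{\top}+E_w\big),\qquad\|E_w\|\leq e^{-d(w)},\]
for unit vectors $u_w,\ell_w$. By the Morse lemma there is $C_0\geq0$ such that $d(ww')\geq d(w)+d(w')-C_0$ whenever the product $ww'$ is reduced. Put $\alpha=e^{-jC_0}/2$ and choose $k_0$ so that $e^{-d(w)}\leq\alpha^2/16$ when $|w|\geq k_0$. Comparing norms, we get $|\ell_w\cdot u_{w'}|\geq\alpha$ for every reduced product with $|w|,|w'|\geq k_0$.

Choose $\mathcal U$ relatively compact, and so small that every perturbation of a reduced word $w$ of length in $[k_0,2k_0)$ has the above form with $\|E_w\|\leq\alpha^2/8$. We may assume that $k\geq k_0$, and we cut $p_1\cdots p_k$ into blocks of such lengths. Let $w,w'$ be consecutive blocks and let $\xi=\lambda u_{w'}+\xi'$ with $|\xi'|\leq\alpha|\lambda|/2$. Then $|\ell_w\cdot\xi|\geq\alpha|\lambda|/2$ and $|E_w\xi|\leq\alpha^2|\lambda|/4$. So the perturbed block $w$ sends $\xi$ to $\lambda_1u_w+\xi_1'$, where $|\xi_1'|\leq\alpha|\lambda_1|/2$ and $|\lambda_1|\geq2|\lambda|$. Starting from the vector $\ell_w$ of the last block, we see that $\|\Lambda^j(g_1\cdots g_k)\|$ grows exponentially in the number of blocks.
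\end{proof}

\section{A random chamber}

In this section and the next we fix an admissible group $G$ with Lie algebra $\g$, a discrete subgroup $\Gamma$, and an absolutely continuous probability measure $m$ on $M=\Gamma\backslash G$ with $\|m\sigma_p-m\|\leq\kappa$ for all $p$. Constants implicit in $O(\kappa)$ are absolute, and $\kappa$ is small.

Choose a compact set $K\subseteq M$ with $m(K)\geq1-\kappa$, and a compact neighbourhood $K'$ of $K\cup\bigcup_pK\sigma_p$. Give $G$ a left-invariant Riemannian metric. We will work with a small parameter $\varepsilon>0$, chosen after $K'$. We write $z\approx z'$ if $d(z,z')\leq C\varepsilon$, for a constant $C$ which depends only on $G$ and may increase from line to line. Right multiplication by $\sigma_p$ is Lipschitz, so it preserves this relation.

\subsection{Even deformations}

We call the edges of $L$ \emph{corners}. Let $\cC$ be the set of corners and $\cC_p$ the set of the four corners at $p$. Write $\g=\g_p^+\oplus\g_p^-$ for the eigenspace decomposition under $\Ad\sigma_p$. An element $e\in\g^{\cC}$ is \emph{even} if $e_c-e_{c'}\in\g_p^+$ for all $p\in S$ and $c,c'\in\cC_p$. The following lemma says that one mirror can be deformed freely while its neighbours move rigidly. It is the reason for working in dimension four.

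\begin{lemma}\label{flexible}
Let $p\in S$ and let $k_q\in\g_p^+$ be given for each $q\sim p$. There is an even element $e$ such that $e_c=k_q$ for all $q\sim p$ and $c\in\cC_q$.
\end{lemma}

\begin{proof}
We first claim that for every $q\in S$, with neighbours $p_1,\dots,p_4$, the map
\[\g\to\bigoplus_{i=1}^4\g_q^-\cap\g_{p_i}^-,\qquad\xi\mapsto\big(\tfrac14(1-\Ad\sigma_q)(1-\Ad\sigma_{p_i})\xi\big)_i\]
is onto. The corresponding statement makes sense for any representation of $\mathrm O^+(4,1)$ and passes to direct summands. Now $\g$ is a summand of $\mathrm{End}(\R^N)$, which is a sum of copies of $\R$, $V$ and $V\otimes V$, where $V=\R^{4,1}$. For $\R$ and $V$ the target is zero. For $V\otimes V$, the $i$th summand of the target is spanned by $v_q\otimes v_{p_i}$ and $v_{p_i}\otimes v_q$. If $u\in v_q^\perp$ then $v_q\otimes u$ projects to $\langle u,v_{p_i}\rangle\,v_q\otimes v_{p_i}$, and similarly for $u\otimes v_q$. The claim follows from Proposition~\ref{graph}(2). Note that the kernel of the $i$th projection is $\g_q^++\g_{p_i}^+$.

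We now choose $f_q\in\g$ for every $q\in S$. Put $f_p=0$. For $q\sim p$, put $f_q=k_q$ and $f_{p'}=k_q$ for the three other neighbours $p'$ of $q$. This is unambiguous because $L$ has no 4-cycles. Put $f_{p'}=0$ for the remaining vertices $p'$ in the same part as $p$. For each remaining vertex $q$ of the other part, use the claim to choose $f_q$ with $f_q-f_{p'}\in\g_q^++\g_{p'}^+$ for all four $p'\sim q$.

For every corner $c=\{p',q\}$ the set $(f_{p'}+\g_{p'}^+)\cap(f_q+\g_q^+)$ is now non-empty, and it contains $k_q$ when $q\sim p$. Choose $e_c$ in this set, taking $e_c=k_q$ when $q\sim p$. Then $e$ is even.
\end{proof}

\subsection{Reflecting a configuration}

A \emph{configuration} is a point $a\in M^{\cC}$. We think of it as a chamber with one frame attached to each corner. Each corner contains exactly one vertex of $X$, so
\[M^{\cC}=\prod_{x\in X}A_x,\qquad\text{where }A_x=M^{\cC_x}.\]
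The \emph{patch} of $a$ at $y$ is its projection $a|_y$ to $B_y=\prod_{x\sim y}A_x$. For a measure $\mu$ on $M^{\cC}$, we write $\mu_x$ and $\mu_y$ for its marginals on $A_x$ and $B_y$.

Let $r_x\colon A_x\to A_x$ be right multiplication by $\sigma_x$ in every coordinate. For $x\sim y$ we define a second involution $r_{xy}$ of $A_x$. Choose a compact set $K_{xy}\supseteq K'$ invariant under $\langle\sigma_x,\sigma_y\rangle$. Choose a small closed ball about $0$ in $\g$, for an $\Ad\sigma_x$-invariant norm, on which $\xi\mapsto z\exp\xi$ is injective for all $z\in K_{xy}$. Listing the corner $\{x,y\}$ first, put
\[r_{xy}(z,z\exp\xi_1,z\exp\xi_2,z\exp\xi_3)=(z\sigma_y,\,z\sigma_y\exp\xi_1,\,z\sigma_y\exp\xi_2,\,z\sigma_y\exp\xi_3)\]
for $z\in K_{xy}$ and $\xi_i$ in the ball, and let $r_{xy}$ be the identity elsewhere. This is a Borel involution which commutes with $r_x$. Let $r_y=\prod_{x\sim y}r_{xy}$, an involution of $B_y$.

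A configuration $a$ is \emph{tight} if there is $z\in K$ such that all coordinates of $a$ are within $\varepsilon$ of $z$ and, for every $y$, all coordinates of $r_y(a|_y)$ are within $\varepsilon$ of $z\sigma_y$.

\begin{prop}\label{chamber}
For every $\varepsilon>0$ there is a probability measure $\mu$ on $M^{\cC}$ such that:
\begin{enumerate}
\item a $\mu$-random configuration is tight with probability $1-O(\kappa)$;
\item every $\mu_y$ is absolutely continuous;
\item $\|r_x\mu_x-\mu_x\|=O(\kappa)$ and $\|r_y\mu_y-\mu_y\|=O(\kappa)$ for all $x$ and $y$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $e$ be a non-degenerate centred Gaussian on the vector space of even elements. Let $f_p$, for $p\in S$, be non-degenerate centred Gaussians on $\g$. Take all of these to be independent. For $R>0$ and a corner $c=\{x,y\}$ put
\[u_c=Re_c+f_x+f_y.\]
The idea is that changing the sign of the $f_p$ imitates a reflection, up to an even error which the large term $Re$ conceals.

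Fix $y$ and a corner $c_0\in\cC_y$. Consider the three differences $u_c-u_{c_0}$ for $c\in\cC_y\smallsetminus\{c_0\}$, and the twelve differences $u_c-u_{\{x,y\}}$ for $x\sim y$ and $c\in\cC_x\smallsetminus\{\{x,y\}\}$. They form a vector
\[\xi=R\,\xi(e)+(\phi,\psi)\in\g^3\times\g^{12},\]
where $\xi(e)$ is the same vector of differences for $e$. Here $\phi$ consists of differences of the $f_x$ with $x\sim y$. The vector $\psi$ consists of the $f_{y'}-f_y$, where $y'$ runs over the twelve distinct vertices at distance two from $y$. Thus $\phi$ and $\psi$ are independent, and $\xi$ is a non-degenerate Gaussian.

Let $J$ act by $\Ad\sigma_y$ on $\g^3$ and trivially on $\g^{12}$. It fixes $\xi(e)$ because $e$ is even. Writing $\phi^+$ for the component of $\phi$ in $(\g_y^+)^3$, we have
\[J\xi=R\,\xi(e)+(2\phi^+,0)+(-\phi,\psi).\]
By Lemma~\ref{flexible}, $(2\phi^+,0)$ lies in the linear subspace which supports $\xi(e)$. For fixed $\phi$, adding it changes the law of $R\,\xi(e)$ by an amount which tends to $0$ as $R\to\infty$. Moreover $(-\phi,\psi)$ has the same law as $(\phi,\psi)$. By dominated convergence, the laws of $J\xi$ and $\xi$ are within $\kappa$ for large $R$. The same argument applies to the three differences $u_c-u_{c'}$ along $\cC_x$, for a fixed $c'\in\cC_x$, and shows that $\Ad\sigma_x$ moves their law by at most $\kappa$. Fix $R$ large enough for all $x$ and $y$.

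Now condition $(e,f)$ to lie in a large ball, of probability at least $1-\kappa$. Let $z$ be an independent point with law $m$. For small $\eta>0$ let $\mu$ be the law of the configuration
\[a_c=z\exp(\eta u_c).\]
This is tight if $z\in K$ and $\eta$ is small, which proves (1).

Define $\xi_\eta$ in the same way as $\xi$, replacing each difference $u_c-u_{c'}$ by $\eta^{-1}\log\big(\exp(-\eta u_{c'})\exp(\eta u_c)\big)$. Then $a|_y=\Psi(a_{c_0},\xi_\eta)$. Here $\Psi\colon M\times\g^{15}\to B_y$ reconstructs a patch from its frame at $c_0$, by multiplying successively by the exponentials of $\eta$ times the entries.

As functions of $(e,f)$, the maps $\xi_\eta$ converge to the linear surjection $\xi$ in $C^1$ on compact sets as $\eta\to0$. For small $\eta$ they are therefore submersions on our ball, which gives (2). Completing $\xi$ to a linear isomorphism and changing variables also shows that the law of $\xi_\eta$ converges to that of $\xi$ in total variation. Since $m$ is absolutely continuous, $\|mg-m\|\to0$ as $g\to1$. So for small $\eta$ the measure $\mu_y$ is within $O(\kappa)$ of $\Psi_*(m\otimes\gamma)$, where $\gamma$ is the unconditioned law of $\xi$.

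Finally, for $z\in K$, for $\xi$ in any fixed bounded set and for $\eta$ small, we have
\[r_y\Psi(z,\xi)=\Psi(z\sigma_y,J\xi).\]
The measure $m\sigma_y\otimes J\gamma$ is within $2\kappa$ of $m\otimes\gamma$, so (3) holds for $y$. The proof for $x$ is the same, since $r_x$ multiplies the base frame by $\sigma_x$ and applies $\Ad\sigma_x$ to the three differences.
\end{proof}

\section{From the random chamber to a square complex}

\subsection{An approximate gluing}

We first construct finite models $\cW_y$ for the walls, and a finite set $\Omega_0$ of chambers which almost covers them.

\begin{prop}\label{approx}
For every sufficiently small $\varepsilon>0$ there is a non-empty partial $X$-set $\Omega_0$ and, for each $y$, a partial $(\{y\}\cup\lk(y))$-set $\cW_y$, a labelling $z\colon\cW_y\to K'$, a map $\pi_y\colon\Omega_0\to\cW_y$ and an integer $n_y$, with the following properties.
\begin{enumerate}
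\item The set $\cW_y$ is the disjoint union of two subsets which are preserved by $\lk(y)$ and interchanged by $y$. Whenever $wp$ is defined, $z(wp)\approx z(w)\sigma_p$.
\item If $x\sim y$ and $\omega x$ is defined, then $\pi_y(\omega)x$ is defined and equals $\pi_y(\omega x)$. Moreover $z(\pi_y\omega)\approx z(\pi_{y'}\omega)$ for all $\omega$, $y$ and $y'$.
\item The fibres of $\pi_y$ have size at most $n_y$, and $n_y|\cW_y|\leq(1+O(\kappa))|\Omega_0|$. All but a proportion $O(\kappa)$ of the points of $\Omega_0$ are complete.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mu$ be given by Proposition~\ref{chamber}.

\emph{Step 1: discretisation.} For each $x$ choose a finite Borel partition $\cA_x$ of $A_x$ whose atoms are permuted by $r_x$, and such that every atom meeting $(K')^{\cC_x}$ has diameter at most $\varepsilon$. Let $\bar\mu$ be the image of $\mu$ in $\prod_x\cA_x$. By resampling each coordinate with probability $O(\kappa)$, we modify $\bar\mu$ so that each marginal $\bar\mu_x$ is replaced by $\frac12(\bar\mu_x+r_x\bar\mu_x)$. These marginals are now exactly $r_x$-invariant.

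Fix $r_x$-invariant probability measures on the $A_x$ in the smooth measure class. Let $\tilde\mu_y$ be the measure on $B_y$ which gives each product of atoms its $\bar\mu_y$-mass, and which has constant density on it with respect to the product of these measures. Its marginal on each $A_x$ is $r_x$-invariant. Since $\mu_y$ is absolutely continuous, martingale convergence allows us to choose the partitions so fine that $\|\tilde\mu_y-\mu_y\|=O(\kappa)$. Then
\begin{equation}\label{flip}
\|r_y\tilde\mu_y-\tilde\mu_y\|=O(\kappa).
\end{equation}
For each product of atoms $b\in\prod_{x\sim y}\cA_x$, let $z(b)\in M$ be some coordinate of some point of $b$.

\emph{Step 2: the walls.} Let $\beta$ be a probability measure on $B_y$, or on $\prod_{x\sim y}\cA_x$, whose four marginals are invariant under the respective $r_x$. A \emph{$\beta$-star} is a random tuple $(b;(b^x)_{x\sim y})$ obtained as follows. The \emph{centre} $b$ has law $\beta$. Given $b$, the $b^x$ are independent, and $b^x$ has the law $\beta$ conditioned on having $x$-coordinate $r_x(b_x)$. The pair $(b,b^x)$ is the \emph{$x$-edge} of the star. Its law is invariant under reversal. By Lemma~\ref{kernels}, if $\beta$ and $\beta'$ are within $O(\kappa)$, then so are the laws of their stars.

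Take a $\tilde\mu_y$-star, and let $t^0$ be the tuple of the five products of atoms which contain its entries. The conditional laws of $\tilde\mu_y$ depend only on the atom of the conditioning coordinate, so $t^0$ is a $\bar\mu_y$-star. Now apply $r_y$ to all five entries. The result is an $r_y\tilde\mu_y$-star, because $r_{xy}$ is a bijection commuting with $r_x$. Let $t^1$ be its tuple of products of atoms. By \eqref{flip}, the law of $t^1$ is within $O(\kappa)$ of that of $t^0$.

The pair $t=(t^0,t^1)$ takes finitely many values. For each $x\sim y$, the joint law of the $x$-edges of $t^0$ and $t^1$ is invariant under reversing both. These conditions are linear equations with rational coefficients on the law of $t$, so this law is within $\kappa$ of a rational probability vector satisfying them. Clearing denominators gives a finite set $Q$, a map $w\mapsto(t^0(w),t^1(w))$ on $Q$, and involutions $w\mapsto wx$ of $Q$ which reverse both $x$-edges.

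Put $\cW_y=Q\times\{0,1\}$, with $y$ changing the second coordinate. Set $t(w,i)=t^i(w)$, and let $z(w,i)$ be the label of the centre of $t^i(w)$. Then for a uniformly random $w\in\cW_y$:
\begin{itemize}
\item[(a)] the law of $t(w)$ is within $O(\kappa)$ of that of a $\bar\mu_y$-star;
\item[(b)] the $x$-edge of $t(wx)$ is the reverse of the $x$-edge of $t(w)$;
\item[(c)] with probability $1-O(\kappa)$, we have $z(w)\in K'$ and $z(wp)\approx z(w)\sigma_p$ for all $p\in\{y\}\cup\lk(y)$.
\end{itemize}
To see (c), note that each entry of a $\tilde\mu_y$-star is a patch of a tight configuration with probability $1-O(\kappa)$. The case $p=y$ then follows from the definition of tightness. The case $p=x$ follows because $b^x$ has $x$-coordinate $r_x(b_x)$.

\emph{Step 3: the gluing equations.} Let $a$ have law $\bar\mu$. Given $a$, choose $a^x$ independently for all $x\in X$, with the law $\bar\mu$ conditioned on having $x$-coordinate $r_x(a_x)$. For each $y$ the tuple
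\[t_y=\big(a|_y;(a^x|_y)_{x\sim y}\big)\]
is a $\bar\mu_y$-star. By (a), it can be coupled with a uniformly random $w_y\in\cW_y$ so that $t(w_y)=t_y$ with probability $1-O(\kappa)$. Given $a$ and all the $a^x$, sample the $w_y$ independently, each from its conditional law given $t_y$. Every $w_y$ is uniformly distributed. With probability $1-O(\kappa)$, the product of atoms $a$ contains a tight configuration and $z(w_y)\approx z(w_{y'})$ for all $y,y'$.

We claim that for every $x$ the laws of $(w_y)_{y\sim x}$ and $(w_yx)_{y\sim x}$ are within $O(\kappa)$. Condition on the pair $(a,a^x)$. As $L$ has no 4-cycles, the four stars $t_y$ with $y\sim x$ involve disjoint sets of the remaining variables $a^{x'}$. They are therefore conditionally independent. The conditional law of $t_y$ depends only on its $x$-edge $e_y=(a|_y,a^x|_y)$. So the four points $w_y$ are conditionally independent, with laws of the form $k_y(e_y)$.

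With probability $1-O(\kappa)$, the edge $e_y$ is the $x$-edge of $t(w_y)$. Write $\bar e_y$ for its reverse. By (b) and the uniformity of $w_y$, the laws of $(e_y,w_y)$ and $(\bar e_y,w_yx)$ are within $O(\kappa)$. Lemma~\ref{kernels} gives
\[\mathbb E\,\|k_y(e_y)\,x-k_y(\bar e_y)\|=O(\kappa).\]
Thus the law of $(w_yx)_{y\sim x}$ is within $O(\kappa)$ of $\mathbb E\bigotimes_{y\sim x}k_y(\bar e_y)$. Interchanging $a$ and $a^x$ preserves their joint law and reverses every $e_y$. So this last measure is the law of $(w_y)_{y\sim x}$, and the claim follows.

\emph{Step 4: the chambers.} Approximate the law of $(w_y)_{y\in Y}$ to within $\kappa$ by a rational probability vector with uniform marginals, and clear denominators. We obtain a finite set $\Omega_0$ and maps $\pi_y\colon\Omega_0\to\cW_y$ with fibres of constant size $n_y$. By the claim, for each $x$ there is an involution, defined on all but a proportion $O(\kappa)$ of $\Omega_0$, with $\pi_y(\omega x)=\pi_y(\omega)x$ for all $y\sim x$.

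Delete from $\cW_y$ every pair $\{w,wy\}$ containing a point which violates the conditions in (c). Delete from $\Omega_0$ every point which maps to a deleted point, or whose labels $z(\pi_y\omega)$ are not all close. Restrict the involutions to what is left. Only a proportion $O(\kappa)$ of each set is affected, so (1)--(3) hold.
\end{proof}

\subsection{Repairing the errors}

We cannot simply ignore the incomplete points of $\Omega_0$, because the walls must be genuine covering spaces of the $\cW_y$. Instead we take many copies of each chamber, and use fewer of them near the errors. This leaves room to close up the walls.

\begin{lemma}\label{repair}
If $\kappa$ is less than an absolute constant, there are a partial $X$-set $\Omega_1$, subsets $D_y$ covering $\Omega_1$, and maps $\pi_y\colon D_y\to\cW_y$ with fibres of constant size, such that:
\begin{enumerate}
\item for $\omega\in D_y$ and $x\sim y$, the point $\omega x$ is defined if and only if $\pi_y(\omega)x$ is, and then $\omega x\in D_y$ and $\pi_y(\omega x)=\pi_y(\omega)x$;
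\item if $\omega x$ is defined, then $\omega\in D_y$ for some $y\sim x$;
\item $z(\pi_y\omega)\approx z(\pi_{y'}\omega)$ for $\omega\in D_y\cap D_{y'}$;
\item a proportion greater than $239/240$ of the points of $\Omega_1$ are complete and lie in every $D_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $\Omega_0$ as a graph with edges $\{\omega,\omega x\}$. Let $\ell$ be a positive integer and put $Q=4^\ell$. Let $h(\omega)$ be the minimum of $\ell$ and the distance from $\omega$ to the set of incomplete points. Define the integer
\[d(\omega)=Q\,(3/4)^{h(\omega)}.\]
Then $d(\omega)=Q$ if $\omega$ is incomplete, and $d(\omega)-d(\omega x)\leq d(\omega)/4$ along every edge. The set $\Omega_1$ will consist of points of three kinds.

For each $\omega\in\Omega_0$ take $Q-d(\omega)$ \emph{full points} placed at $\omega$. They lie in every $D_y$ and have the same images under the $\pi_y$ as $\omega$. For each edge $\{\omega,\omega x\}$, use $x$ to pair as many full points at $\omega$ as possible with full points at $\omega x$. If $\omega x=\omega$, let $x$ fix them.

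If $d(\omega x)>d(\omega)$, this leaves $d(\omega x)-d(\omega)$ full points at $\omega$ unpaired. Pair each of them with a new \emph{$x$-point} placed at $\omega x$. An $x$-point lies in $D_y$ exactly when $y\sim x$, and for these $y$ it has the same image as $\omega x$. There are no full points at an incomplete $\omega$, so all full points are now complete.

The number of points of $D_y$ placed at $\omega$ is at most $Q-d(\omega)+4\cdot d(\omega)/4=Q$. Hence the fibres of $\pi_y$ have size at most $Qn_y$. Add \emph{single points}, each belonging to just one $D_y$, until all these fibres have size exactly $Qn_y$.

Now fix $x\sim y$ and $w\in\cW_y$ such that $wx$ is defined. The pairs formed so far along $x$ match points over $w$ with points over $wx$. So equally many points over $w$ and over $wx$ are still unpaired along $x$. Each of these is a single point or an $x'$-point with $x'\neq x$. Since $L$ has no 4-cycles, it lies in no $D_{y'}$ with $y'\sim x$ and $y'\neq y$. We can therefore pair them along $x$ arbitrarily, letting $x$ fix them if $wx=w$, and different choices of $y$ do not interfere. Properties (1)--(3) hold by construction.

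At most $121^\ell O(\kappa)|\Omega_0|$ points of $\Omega_0$ have $h(\omega)<\ell$. So the number of full points is at least
\[\big(1-(3/4)^\ell-121^\ell O(\kappa)\big)\,Q|\Omega_0|.\]
Each of the $120$ sets $D_y$ contains all the full points and has size $Qn_y|\cW_y|\leq(1+O(\kappa))Q|\Omega_0|$. Property (4) follows by choosing $\ell$ large and then $\kappa$ small.
\end{proof}

\subsection{Gluing along the walls}

\begin{prop}\label{exact}
If $\kappa$ is less than an absolute constant, then for every sufficiently small $\varepsilon>0$ there are a partial $S$-set $\Omega$ and a labelling $z\colon\Omega\to K'$ with the following properties. A proportion greater than $239/240$ of the points of $\Omega$ are complete, and $z(\omega p)\approx z(\omega)\sigma_p$ whenever $\omega p$ is defined.
\end{prop}

\begin{proof}
Replace $\Omega_1$ by $\Omega_1\times(\Z/2)^X$ and $\cW_y$ by $\cW_y\times(\Z/2)^{\lk(y)}$, where each $x$ also changes its own coordinate. All the properties above persist, and no $x$ has a fixed point. Thus $\Omega_1$ is a graph whose edges are coloured by $X$, and $\cW_y$ is a graph whose edges are coloured by $\lk(y)$. The involution $y$ is an automorphism of $\cW_y$ which preserves no component.

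Regard $D_y$ as the subgraph of $\Omega_1$ using only the colours in $\lk(y)$, and call its components \emph{walls}. By Lemma~\ref{repair}(1), the map $\pi_y\colon D_y\to\cW_y$ is a covering of constant degree.

Consider two distinct lifts of walls to the universal cover of a component of $\Omega_1$. If they belong to the same $y$, they are disjoint. Otherwise they have at most one colour in common, as $L$ has no 4-cycles. Their intersection is connected and adjacent edges have different colours, so they share at most one edge. Their stabilisers therefore intersect trivially. Hence the fundamental groups of the walls in each component of $\Omega_1$ form a malnormal family.

For each pair $\{C,Cy\}$ of components of $\cW_y$, identify $C$ with $Cy$ using $y$. Choose a finite connected regular cover $\widehat C\to C$ which factors through the covers corresponding to the subgroups $\dot H_i$ of Theorem~\ref{MSQT}, for all walls over $C$ or $Cy$. By that theorem, each component of $\Omega_1$ has a finite regular cover in which every wall over $C$ or $Cy$ is isomorphic to $\widehat C$ as a covering space. This holds for all $y$ and $C$ simultaneously. Taking disjoint copies of these covers, we obtain a cover $\Omega\to\Omega_1$ of constant degree.

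The preimage of $D_y$ in $\Omega$ still covers $\cW_y$ with constant degree, so it has equally many walls over $C$ and over $Cy$. Pair these walls. Define $y$ on each pair by an isomorphism covering $y\colon C\to Cy$, together with its inverse. Then $y$ is defined exactly on the preimage of $D_y$, where it commutes with every $x\sim y$. So $\Omega$ is a partial $S$-set, and Lemma~\ref{repair}(4) gives the required proportion of complete points.

Finally, put $z(\omega)=z(\pi_y\omega)$ for some $y$ for which this is defined. The estimate $z(\omega p)\approx z(\omega)\sigma_p$ follows from Lemma~\ref{repair}(1)--(3) and Proposition~\ref{approx}(1).
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{general}]
Take $\kappa$ as in Proposition~\ref{exact}, and let $\Omega$ and $z$ be given by that proposition for a small $\varepsilon$. By Lemma~\ref{positive}, some component $Z$ of $Z(\Omega)$ has positive Euler characteristic and incoherent fundamental group. Give each vertex $(\omega,e)$ of $Z$ the label $z(\omega)$.

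For each oriented edge $f$ of colour $p$, from $v$ to $v'$, choose $g_f\in G$ with
\[z(v)\,g_f=z(v')\qquad\text{and}\qquad g_f\approx\sigma_p,\]
in such a way that reversing $f$ inverts $g_f$. The product of the $g_f$ around a square is within $C\varepsilon$ of $(\sigma_x\sigma_y)^2=1$, and it fixes a point of $K'$. As $K'$ is compact and does not depend on $\varepsilon$, this product is trivial when $\varepsilon$ is small. Multiplying the $g_f$ along loops at a base vertex $v_0$ therefore defines a homomorphism $\rho$ from $\pi_1Z$ to the stabiliser of $z(v_0)$, which is a conjugate of $\Gamma$.

For small $\varepsilon$ we also have $g_f\in\sigma_p\mathcal U$, where $\mathcal U$ is given by Lemma~\ref{stable}. Every $h\in\pi_1Z$ is represented by a loop which spells a reduced word, so
\[\|\rho(h)\|\geq c_1e^{c_2|h|},\]
where $|h|$ is the word length in $W$. By convexity, $|h|$ is comparable to the word length in $\pi_1Z$. A linear upper bound on $\log\|\rho(h)\|$ is automatic. The kernel of $\rho$ is thus finite, and hence trivial, because $\pi_1Z$ is torsion-free. Conjugating $\rho$ into $\Gamma$ completes the proof.
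\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Passing to a finite index subgroup does not change $\delta(\Gamma)$, so we may assume that $\Gamma$ is torsion-free. The group $G=\mathrm O^+(n,1)$ is admissible. Let $r=d(o,\sigma_po)$, which depends on neither $p$ nor $n$, and put $\varepsilon_0=\min\{1,(\kappa/r)^2\}$.

Suppose that $\delta=\delta(\Gamma)>n-1-\varepsilon_0$. Then $\delta\geq(n-1)/2$. By Sullivan's theorem \cite{Sullivan}, the bottom of the spectrum of the Laplacian on $\Gamma\backslash\Hy^n$ equals $\delta(n-1-\delta)$, which is less than $n\varepsilon_0$. Choose a smooth compactly supported real function $f$ on $\Gamma\backslash\Hy^n$ with $\|f\|_2=1$ and $\|\nabla f\|_2^2<n\varepsilon_0$, and lift it to the frame bundle $\Gamma\backslash G$.

Let $\pi$ be the right regular representation on $L^2(\Gamma\backslash G)$, and let $a_t$ be the frame flow. Averaging over directions shows that the derivative of $f$ along $a_t$ has $L^2$-norm $\|\nabla f\|_2/\sqrt n$. The function $f$ is $\mathrm O(n)$-invariant and $\sigma_p\in\mathrm O(n)\,a_r\,\mathrm O(n)$. Hence
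\[\|\pi(\sigma_p)f-f\|_2=\|\pi(a_r)f-f\|_2\leq r\sqrt{\varepsilon_0}\leq\kappa.\]
By the Cauchy--Schwarz inequality, the probability measure with density $f^2$ is moved by at most $\kappa$ under each $\sigma_p$. So Theorem~\ref{general} applies. For $g\in G$ we have $\log\|g\|=d(o,go)$, so the subgroup $H=\rho(\pi_1Z)$ is quasi-isometrically embedded in $\Hy^n$. That is, it is convex cocompact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lattices}]
Coherence is unaffected by passing to finite index subgroups and to quotients by finite normal subgroups. We may therefore assume that $G_0=G_1\times G_2$, where $G_1$ is the identity component of a listed group and $G_2$ is an adjoint semisimple group.

The group $G_1$ is a cocompact subgroup of the corresponding group $\widehat G_1$ among
\begin{gather*}
\mathrm O(p,q),\quad\mathrm U(p,q),\quad\mathrm{Sp}(p,q),\quad\{g\in\mathrm{GL}_n(\mathbb K):|\det g|=1\},\\
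\mathrm O_n(\C),\quad\mathrm{Sp}_{2n}(\R),\quad\mathrm{Sp}_{2n}(\C),\quad\mathrm{SO}^*(2n),
\end{gather*}
where $\mathbb K$ is $\R$, $\C$ or $\mathbb H$. Each of these is admissible in its defining representation, regarded as a real representation. For the first five, extend scalars in $\R^{4,1}$ and add a trivial summand. For the last three, use the inclusions $\mathrm{GL}_n(\R)\leq\mathrm{Sp}_{2n}(\R)\leq\mathrm{Sp}_{2n}(\C)$ and $\mathrm U(4,n-4)\leq\mathrm{SO}^*(2n)$, together with the self-duality of $\R^{4,1}$.

Adding the adjoint representation of $G_2$, we see that $G=\widehat G_1\times G_2$ is admissible. A lattice $\Gamma$ in $G_0$ is also a lattice in $G$, so $\Gamma\backslash G$ carries an absolutely continuous $G$-invariant probability measure. Theorem~\ref{general} shows that $\Gamma$ is incoherent.
\end{proof}

\begin{thebibliography}{MDSB85}

\bibitem[Ago08]{Agol08}
I.~Agol. Criteria for virtual fibering. \emph{J. Topol.}, 1(2):269--284, 2008.

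\bibitem[Ago13]{Agol13}
I.~Agol. The virtual Haken conjecture. \emph{Doc. Math.}, 18:1045--1087, 2013. With an appendix by I.~Agol, D.~Groves and J.~Manning.

\bibitem[AGM16]{AGM}
I.~Agol, D.~Groves and J.~F. Manning. An alternate proof of Wise's malnormal special quotient theorem. \emph{Forum Math. Pi}, 4:e1, 2016.

\bibitem[BM94]{BM}
B.~H. Bowditch and G.~Mess. A 4-dimensional Kleinian group. \emph{Trans. Amer. Math. Soc.}, 344(1):391--405, 1994.

\bibitem[Bow09]{Bowen09}
L.~Bowen. Free groups in lattices. \emph{Geom. Topol.}, 13(5):3021--3054, 2009.

\bibitem[Bow15]{Bowen15}
L.~Bowen. Cheeger constants and $L^2$-Betti numbers. \emph{Duke Math. J.}, 164(3):569--615, 2015.

\bibitem[Dav08]{Davis}
M.~W. Davis. \emph{The geometry and topology of Coxeter groups}. Princeton University Press, 2008.

\bibitem[Doy88]{Doyle}
P.~G. Doyle. On the bass note of a Schottky group. \emph{Acta Math.}, 160:249--284, 1988.

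\bibitem[FH99]{FH}
M.~Feighn and M.~Handel. Mapping tori of free group automorphisms are coherent. \emph{Ann. of Math. (2)}, 149(3):1061--1077, 1999.

\bibitem[FSP26]{FSP}
S.~P. Fisher and P.~S\'anchez-Peralta. Coherent RFRS groups, 2026. With an appendix by M.~Linton. arXiv:2603.16763.

\bibitem[GS01]{GS}
M.~Goldstein and W.~Schlag. H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions. \emph{Ann. of Math. (2)}, 154(1):155--203, 2001.

\bibitem[HW08]{HW}
F.~Haglund and D.~T. Wise. Special cube complexes. \emph{Geom. Funct. Anal.}, 17(5):1551--1620, 2008.

\bibitem[JL25]{JL}
A.~Jaikin-Zapirain and M.~Linton. On the coherence of one-relator groups and their group algebras. \emph{Ann. of Math. (2)}, 201(3):909--959, 2025.

\bibitem[KM12]{KM}
J.~Kahn and V.~Markovic. Immersing almost geodesic surfaces in a closed hyperbolic three manifold. \emph{Ann. of Math. (2)}, 175(3):1127--1190, 2012.

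\bibitem[Kap13]{Kap}
M.~Kapovich. Noncoherence of arithmetic hyperbolic lattices. \emph{Geom. Topol.}, 17(1):39--71, 2013. arXiv:1005.4135.

\bibitem[KP91]{KP}
M.~Kapovich and L.~Potyagailo. On the absence of Ahlfors' finiteness theorem for Kleinian groups in dimension three. \emph{Topology Appl.}, 40(1):83--91, 1991.

\bibitem[KPV08]{KPV}
M.~Kapovich, L.~Potyagailo and E.~Vinberg. Noncoherence of some lattices in $\mathrm{Isom}(\mathbb H^n)$. \emph{Geom. Topol. Monogr.}, 14:335--351, 2008.

\bibitem[Kud22]{Kud}
M.~Kudlinska. On subgroup separability of free-by-cyclic and deficiency 1 groups, 2022. arXiv:2211.05752.

\bibitem[MDSB85]{MDSB}
R.~Mosseri, D.~P. DiVincenzo, J.~F. Sadoc and M.~H. Brodsky. Polytope model and the electronic and structural properties of amorphous semiconductors. \emph{Phys. Rev. B}, 32:3974--4000, 1985.

\bibitem[NW01]{NW}
G.~A. Niblo and D.~T. Wise. Subgroup separability, knot groups and graph manifolds. \emph{Proc. Amer. Math. Soc.}, 129(3):685--693, 2001.

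\bibitem[Osi07]{Osin}
D.~V. Osin. Peripheral fillings of relatively hyperbolic groups. \emph{Invent. Math.}, 167(2):295--326, 2007.

\bibitem[Rob05]{Roblin}
T.~Roblin. Un th\'eor\`eme de Fatou pour les densit\'es conformes avec applications aux rev\^etements galoisiens en courbure n\'egative. \emph{Israel J. Math.}, 147:333--357, 2005.

\bibitem[Sco73]{Scott}
G.~P. Scott. Finitely generated 3-manifold groups are finitely presented. \emph{J. London Math. Soc. (2)}, 6:437--440, 1973.

\bibitem[Sul87]{Sullivan}
D.~Sullivan. Related aspects of positivity in Riemannian geometry. \emph{J. Differential Geom.}, 25(3):327--351, 1987.

\bibitem[Sun19]{Sun}
H.~Sun. Non-LERFness of arithmetic hyperbolic manifold groups and mixed 3-manifold groups. \emph{Duke Math. J.}, 168(4):655--696, 2019.

\bibitem[Vin85]{Vinberg}
E.~B. Vinberg. Hyperbolic reflection groups. \emph{Russian Math. Surveys}, 40(1):31--75, 1985.

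\bibitem[Wis21]{Wise}
D.~T. Wise. \emph{The structure of groups with a quasiconvex hierarchy}. Annals of Mathematics Studies 209. Princeton University Press, 2021.

\bibitem[Woo21]{Woodhouse}
D.~J. Woodhouse. Revisiting Leighton's theorem with the Haar measure. \emph{Math. Proc. Cambridge Philos. Soc.}, 170(3):615--623, 2021.

\end{thebibliography}

\end{document}
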